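\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\title{Round Rotor-Router Aggregates\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\df}{\textbf}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newcounter{mycount}
\newenvironment{ilist}{\begin{list}{\rm(\roman{mycount})}%
   {\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}

\begin{document}
\maketitle

\begin{abstract}
We prove that rotor-router aggregation on $\Z^d$ stays within bounded distance of a Euclidean ball, in every dimension, when the rotors start aligned and cycle through $e_1,\dots,e_d,-e_1,\dots,-e_d$, and more generally when they are periodic and centrally symmetric. For these rotors this answers a question of Levine and Peres, whose bound was logarithmic in the radius. We also find the limiting centre of mass. For arbitrary periodic rotors we show that the error is bounded in almost every direction.
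\end{abstract}

\section{Introduction}

\df{Rotor-router aggregation} is a deterministic growth model due to Propp. Each vertex of $\Z^d$ sends the particles that leave it to its $2d$ neighbours in a fixed cyclic order. To \df{fire} a vertex is to make it send one particle. The cyclic orders, together with the first neighbour to be served by each vertex, make up a \df{rotor system}. Particles are released one at a time from the origin. Each is passed from vertex to vertex until it finds an unoccupied one, where it remains. The set $A_n$ occupied by the first $n$ particles is the \df{aggregate}.

Throughout, $d\geq2$, and $r$ is the radius for which the Euclidean ball $B(0,r)$ has volume $n$. In the \df{standard} system, every vertex uses the directions $e_1,\dots,e_d,-e_1,\dots,-e_d$ in that order, starting with $e_1$.

Levine and Peres \cite{lp09,lp17} proved that for any rotor system, $A_n$ lies between the balls of radii $r\pm C\log r$. In \cite{lp17} they ask whether the error on $\Z^d$ is $O(1)$. The question comes from planar simulations, in which the outradius and inradius differ by less than $2$ after millions of particles; see \cite{df,fl,jls,kleber}. We answer it for the standard system in every dimension, and for a class of systems containing it.

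A rotor system is \df{periodic} if it is invariant under translation by $q\Z^d$ for some $q\geq 1$. A periodic system is \df{symmetric} if its image under some point reflection $x\mapsto a-x$ of $\Z^d$ is the system obtained by firing each vertex $x$ a certain number $\theta(x)$ of times, where $\theta$ is periodic and each vertex receives as many particles as it sends. The \df{offset} $c\in\R^d$ is half the total displacement caused by these firings, per vertex. The standard system is symmetric, with $\theta\equiv d$ and $c=(\frac12,\dots,\frac12)$. For examples with $\theta\equiv0$, use any order of the directions at even vertices, and its negative at odd vertices.

\begin{thm}\label{T:round}
For any $d\geq 2$ and any symmetric rotor system on $\Z^d$, there is a constant $C$ such that for all $n$,
\[
B(0,r-C)\cap\Z^d\;\subseteq\; A_n\;\subseteq\; B(0,r+C).
\]
\end{thm}

Without symmetry we obtain a bound in almost every direction. For a unit vector $\nu$, let $W(\nu)$ be the supremum of $\big||x|-r\big|$, over all $n$ and all vertices $x$ with $|x-r\nu|\leq\sqrt r$ that belong to exactly one of $A_n$ and $B(0,r)$.

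\begin{thm}\label{T:ae}
For any periodic rotor system there is a constant $C$ such that $\{\nu:W(\nu)>t\}$ has spherical measure at most $Ce^{-t/C}$ for all $t>0$. In particular $W$ is finite almost everywhere.
\end{thm}

This applies to aligned rotors with any cyclic order. We do not know whether $W$ is bounded for every periodic system, and we make no claim about non-periodic ones. However, the surface of the aggregate has bounded roughness in all directions.

\begin{thm}\label{T:flat}
For any periodic rotor system there is a constant $C$ such that $|y|\leq|x|+C$ whenever $x\notin A_n$ and $y\in A_n$ are vertices with $|x-y|\leq\sqrt r$.
\end{thm}

In the symmetric case, the average effect of the bounded error is a translation. Let $A_n^\square$ be the union of the unit cubes centred at the vertices of $A_n$.

\begin{thm}\label{T:centre}
For a symmetric rotor system with offset $c$, and any continuous $f:\R^d\to\R$,
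\[
\int_{A_n^\square}f(x/r)\,dx=\int_{B(c,r)}f(x/r)\,dx+o(r^{d-1})
\qquad\text{as }n\to\infty.
\]
In particular the centre of mass of $A_n$ converges to $c$.
\end{thm}

For the standard planar system, the limit $(\frac12,\frac12)$ was suggested by simulation; see \cite{fl}.

Our comparison lemma resembles the reflecting boundary argument of Angel and Holroyd \cite[Lemmas 8 and 9]{ah}. They confine a rotor walk to a finite set by having each boundary vertex serve the set first, and then counting the particles that such a vertex sends and receives. In effect they compare the walk with a pattern of firings that has no net flow across any edge, and they repeat this along a nested family of boundaries. Here we compare the process with translates and mirror images of itself. The level sets of the difference, spaced one full turn apart, form nested boundaries across which the two flows can differ in only one direction (Lemma~\ref{compare}).

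At scales below $\sqrt r$, comparison with translates turns a single misplaced vertex into a whole misplaced layer, which has too much mass. At larger scales it shows that the mean rounding error of the rotors is determined by the Hessian of the limiting odometer, away from arithmetic resonances. That step adapts Minty's monotonicity argument \cite{minty} and the div-curl lemma of Murat and Tartar \cite{murat}. The operator $L$ below is the stack Laplacian of \cite{fl}, and the summation of rounding errors against a Green function follows \cite{hp,lp09,lp17}.

\section{Comparison}

Here we fix notation, prove the comparison lemma, and record the estimates that we need from \cite{lp17}. The rotor system is periodic, and $q$ is a period of it (and of $\theta$, in the symmetric case). Constants $C$, and those implicit in $O(\cdot)$, depend only on $d$ and the system unless indicated. We may assume that $n$ is large, and we write $A=A_n$.

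A \df{lattice function} is a function on $\Z^d$, also regarded as a function on $\R^d$ that is constant on the unit cube centred at each vertex. We ignore the null set of cube faces. Write $D$ for the ordinary derivative, and put
\[
\nabla_i\psi(x):=\psi(x+\tfrac12e_i)-\psi(x-\tfrac12e_i),\qquad
\dv V:=\sum_i\nabla_iV_i,\qquad \Delta:=\dv\nabla .
\]
Thus $\Delta$ is the graph Laplacian. Fix a smooth even probability density $\varphi$ that is positive on the open unit ball and zero elsewhere, and let $\varphi_S(x):=S^{-d}\varphi(x/S)$.

Let $M_e(x,k)$ be the number of particles sent from $x$ to $x+e$ in the first $k$ firings of $x$. Extend this to all $k\in\Z$ by $M_e(x,k+2d)=M_e(x,k)+1$. It is non-decreasing in $k$ and lies within $1$ of $k/2d$. For $v:\Z^d\to\Z$, define the \df{flow} $J^v$ by giving $J_i^v$ the value
\[
M_{-e_i}\big(y+e_i,v(y+e_i)\big)-M_{e_i}\big(y,v(y)\big)
\]
on the unit cube centred at $y+\frac12e_i$, for each vertex $y$. Then $Lv:=\dv J^v$ is the net gain of particles when each $x$ fires $v(x)$ times. The \df{polarization} is the rounding error $P^v:=\nabla v/2d-J^v$. It satisfies
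\begin{equation}\label{basic}
|P^v_i|\leq2,\qquad \Delta v/2d=Lv+\dv P^v .
\end{equation}
These constructions commute with translation by $q\Z^d$. For $k\in\Z^d$, adding $2d\,k\cdot x$ to $v$ adds $k$ to $J^v$.

\begin{lemma}\label{compare}
Let $v,v':\Z^d\to\Z$.
\begin{ilist}
\item We have $(J^v-J^{v'})\cdot\nabla\big\lceil (v-v')/2d\big\rceil\geq0$ everywhere.
\item If $v(x)=v'(x)$, and $v\leq v'$ at the neighbours of $x$, then $Lv(x)\leq Lv'(x)$.
\end{ilist}
\end{lemma}

\begin{proof}
Suppose that $\lceil (v-v')/2d\rceil$ equals $j$ at $y$ and exceeds $j$ at a neighbour $y'$. Adding $j$ full turns to $v'$ at every vertex does not alter its flow, so we may assume $v(y)\leq v'(y)$ and $v(y')>v'(y')$. Then $v$ sends at least as many particles from $y'$ to $y$ as $v'$ does, and at most as many from $y$ to $y'$. So each term of the scalar product in (i) is non-negative. In (ii), $x$ sends equally many particles under $v$ and $v'$, and receives at least as many under $v'$.
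\end{proof}

The \df{odometer} $u(x)$ is the number of times $x$ fires during the formation of $A$. We have $Lu=1_A-n\delta_0$, and $u=0$ off $A$. Write $P=P^u$.

\begin{lemma}[Levine and Peres]\label{known}\ 
\begin{ilist}
\item $B(0,r-C\log r)\cap\Z^d\subseteq A\subseteq B(0,r+C\log r)$.
\item If $x,y$ are vertices with $u(y)=0$ and $|x-y|\leq|y|/3$, then $u(x)\leq C|x-y|^2$.
\item Let $y\in A$, and let $t<|y|$ be a positive integer. If $u\leq m$ on the component of $y$ in $\{x\in A:\|x-y\|_1\leq t\}$, then $(1+1/m)^t\leq(2t+1)^d$.
\end{ilist}
\end{lemma}

\begin{proof}
Part (i) is \cite[Theorem 4.1]{lp17}. By \cite[\S4.1]{lp17}, a non-negative lattice function with $\psi(0)=0$ and $|\Delta\psi|\leq1$ on $B(0,2\rho)$ satisfies $\psi(x)\leq C|x|^2$ at the vertices of $B(0,\rho)$. This gives (ii), since $|\Delta u|\leq C$ off the origin by \eqref{basic}.

For (iii) we apply the counting argument of the same section to one component. Let $V_j$ be the number of its vertices within $\ell^1$-distance $j$ of $y$. For $j<t$, the particles occupying them were supplied by vertices of the component at distance $j+1$. Hence $V_j\leq m(V_{j+1}-V_j)$.
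\end{proof}

Parts (i) and (ii) imply that for $0\leq t\leq r/10$,
\begin{equation}\label{crude}
u(x)\leq C(t+\log r)^2\qquad\text{if }|x|\geq r-t.
\end{equation}

\section{Flat windows}

We deduce Theorem~\ref{T:flat} from a formula that locates the surface of the aggregate up to a bounded error. Put $R:=\sqrt r$. Let $B=B(0,\varrho)$ be a ball all of whose vertices lie in $A$, with $0\leq r-\varrho\leq C\log r$. Let $\Phi$ be the Newtonian kernel, whose ordinary Laplacian is $-\delta_0$. The Green function of $B$ is
\begin{equation}\label{green}
G(x,y)=\Phi(y-x)-\Phi\big(|x|y/\varrho-\varrho x/|x|\big),
\end{equation}
where the last term is defined by continuity at $x=0$. It obeys the standard bounds
\begin{equation}\label{kernel}
|D_x^iD_y^jG(x,y)|\leq C|x-y|^{2-d-i-j},\qquad x,y\in\overline B,\quad 1\leq i+j\leq3.
\end{equation}

Given a unit vector $\nu$ and a vector $p$ with $|p|\leq2\sqrt d$, let $x_0:=\varrho\nu$ and
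\begin{equation}\label{sigma}
K(y):=-(\nu\cdot D_x)D_yG(x_0,y),\qquad
\sigma:=\int_{B\setminus B(x_0,20R)}(P-p)\cdot K.
\end{equation}
By \eqref{kernel} we have $|\sigma|\leq C\log r$. Define the \df{depth} of a point $x$ to be
\[
s(x):=r+\sigma-\nu\cdot x .
\]
On $B(x_0,10R)$ it equals $r+\sigma-|x|+O(1)$.

\begin{prop}\label{window}
For any periodic rotor system, every vertex of $B(x_0,2R)$ with $s\geq C$ lies in $A$, and no vertex of $B(x_0,2R)$ with $s\leq-C$ does. The constant does not depend on $n$, $\nu$ or $p$.
\end{prop}

The proof needs only a coarse description of the odometer. Let
\[
\Psi(x):=|x|^2/2d+n\Phi(x)-\text{const},
\]
with the constant chosen so that $\Psi=0$ when $|x|=r$. Near that sphere we have $\Psi(x)=\frac12(r-|x|)^2+O(|r-|x||^3/r)$. Writing $\hat x=x/|x|$, the Hessian of $\Psi$ is
\begin{equation}\label{hessian}
H(x)=I/d+(r/|x|)^d\,\big(\hat x\hat x^{\top}-I/d\big).
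\end{equation}

\begin{lemma}\label{coarse}\ 
\begin{ilist}
\item Fix $\delta>0$. If $\delta r\leq|x|\leq\varrho-20R$ and $1\leq S\leq R$, then there is a quadratic polynomial $Q$ with Hessian $H(x)$ such that $|u/2d-Q|\leq C_\delta S$ at the vertices of $B(x,10S)$.
\item At the vertices of $B(x_0,10R)$ we have $u/2d=\frac12(s^+)^2+O(R)$.
\end{ilist}
\end{lemma}

\begin{proof}
There is a lattice function $g$ with $\Delta g=-\delta_0$ and $g(x)=\Phi(x)+O(|x|^{-d})$ at vertices $x\neq0$; see \cite[Chapter 4]{ll}. Let $\Gamma$ be the lattice function obtained by replacing $\Phi$ with $g$ in the definition of $\Psi$. Then $\Gamma=\Psi+O((r/|x|)^d)$ at non-zero vertices, and $w:=u/2d-\Gamma$ satisfies $\Delta w=\dv P$ at the vertices of $B$. We claim that at these vertices,
\begin{equation}\label{represent}
w(x)=\chi(x)+O(R),\qquad\text{where }\chi(x):=\int_BP(y)\cdot D_yG(x,y)\,dy.
\end{equation}

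Let $t=\varrho-|x|$. Since $D_yG(x,y)$ vanishes for $x\in\partial B$, the bounds \eqref{kernel} give $|\chi(x)|\leq Ct\log(2\varrho/t)\leq Cr$. If $t\leq r^{1/4}$ then both $\chi(x)$ and $w(x)$ are $O(R)$, the latter by \eqref{crude}.

If $t>r^{1/4}$, let $\widetilde G$ be the lattice function of $y$ obtained by replacing $\Phi(y-x)$ with $g(y-x)$ in \eqref{green}. For $y\in B$ the argument of the second term of \eqref{green} has norm at least $\max(t,|x-y|)$. So Taylor expansion gives
\[
\Delta\widetilde G(y)=-\delta_x(y)+O\big((t+|x-y|)^{-d-2}\big).
\]
Multiply $\Delta w=\dv P$ by $\widetilde G$ and sum by parts over the vertices of $B$. Within distance $O(1)$ of $\partial B$ we have $|w|\leq C\log^2r$ and $|\widetilde G(y)|\leq C|x-y|^{1-d}$, so the boundary terms total $O(\log^3r)$. Also $\int_B|\nabla\widetilde G-D_yG|\leq C\log r$. Therefore
\[
|w(x)-\chi(x)|\leq C\log^3r+Ct^{-2}\max_{B\cap\Z^d}|w|.
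\]
Since $t^2>R$, the two cases together give first $\max|w|\leq Cr$, and then \eqref{represent}.

Replacing $P$ with $P-p$ does not change $\chi$, because $G(x,\cdot)$ vanishes on $\partial B$. Make this replacement, take any $x\in\overline B$, and split the integral defining $\chi$ at $|y-x|=20R$. By \eqref{kernel}, on $B\cap B(x,10R)$ the inner part is $O(R)$, and the outer part has second derivatives $O(1/R)$. So on this set, $\chi$ is within $O(R)$ of the affine Taylor polynomial of the outer part at $x$.

For (ii) take $x=x_0$. The outer part vanishes on $\partial B$ near $x_0$, so its Taylor polynomial is $y\mapsto\sigma(\varrho-\nu\cdot y)$. At vertices $y$ of $B\cap B(x_0,10R)$ we obtain
\[
u(y)/2d=\tfrac12(r-\nu\cdot y)^2+\sigma(\varrho-\nu\cdot y)+O(R)=\tfrac12s(y)^2+O(R),
\]
and here $s\geq-C\log r$. At the other vertices of $B(x_0,10R)$, both $u$ and $(s^+)^2$ are $O(\log^2r)$. This proves (ii).

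For (i), let $E(\rho)$ be the uniform distance from $w$ to the affine functions, on the vertices of $B(x,\rho)$. We have shown that $E(10R)\leq CR$. For $1\leq\rho\leq10R$, on $B(x,\rho)$ the function $w$ differs by $O(\rho)$ from a discrete harmonic function. Indeed, one may add $g*\dv P'$, where $P'$ is $P$ restricted to the edges meeting this ball, and use $|\nabla g(y)|\leq C(1+|y|)^{1-d}$. The second-difference estimate for discrete harmonic functions \cite[Chapter 6]{ll} now gives
\[
E(\lambda\rho)\leq C\lambda^2E(\rho)+C\rho
\]
for small $\lambda$ with $\lambda\rho\geq1$. Fixing $\lambda$ with $C\lambda\leq\frac12$ and iterating, we get $E(10S)\leq CS$. Finally, at the vertices of $B(x,10S)$, the function $\Gamma$ is within $C_\delta(1+S^3/r)\leq C_\delta S$ of the quadratic Taylor polynomial of $\Psi$ at $x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{window}]
Consider the lattice functions $U:=\frac12(s^+)^2$ and $f(x):=\varphi((x-x_0)/R)$. We have $0\leq\Delta U\leq1$, with $\Delta U=1$ where $s\geq1$ and $\Delta U=0$ where $s\leq-1$. Suppose that $v:\Z^d\to\Z$ satisfies $v/2d=U+O(R)$ at the vertices of $B(x_0,R+2)$. Then \eqref{basic} gives
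\begin{equation}\label{mass}
\sum f\,(Lv-\Delta U)=\sum(v/2d-U)\,\Delta f+\int\nabla f\cdot P^v=O(R^{d-1}).
\end{equation}
We apply this to envelopes of nearly tangential translates of $u$. For a constant $C_0$, large enough for the two uses below, let
\begin{gather*}
Z:=\{z\in q\Z^d:|z|\leq6R,\ |\nu\cdot z|\leq C_0\},\\
u_-:=\min_{z\in Z}u(\cdot+z),\qquad u_+:=\max_{z\in Z}u(\cdot+z).
\end{gather*}
These translations change depths by at most $C_0$, so $u_\pm/2d=U+O(R)$ on $B(x_0,R+2)$, by Lemma~\ref{coarse}(ii). On this ball, Lemma~\ref{compare}(ii) shows that
\begin{equation}\label{envelope}
Lu_-\leq1,\qquad Lu_+\geq1_{\{u_+>0\}}.
\end{equation}

Suppose that $x_1\in B(x_0,2R)$ is a vertex not in $A$, of depth $s_1>2$. By Lemma~\ref{known}(i), $s_1\leq C\log r$. Every residue class modulo $q$ has a vertex within distance $q\sqrt d$ of $x_1$, and there $u\leq C$ by Lemma~\ref{known}(ii). Hence $u_-\leq C$ at all vertices of $B(x_0,R+2)$ with $|s-s_1|\leq2$. Let $v:=u_-1_{\{s\geq s_1\}}$, which still satisfies the hypothesis of \eqref{mass}. On the support of $f$, the function $Lv-\Delta U$ is at most $C$ where $|s-s_1|\leq1$. Elsewhere it is non-positive, and it equals $-1$ where $1\leq s<s_1-1$. So the left side of \eqref{mass} is at most $(C-s_1/C)R^{d-1}$, and thus $s_1\leq C$.

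Suppose instead that $x_1\in B(x_0,2R)$ is a vertex of $A$, of depth $s_1<-1$. Again $|s_1|\leq C\log r$. Some path in $A$ joins $x_1$ to $B$ within distance $r^{1/4}$ of $x_1$. Otherwise \eqref{crude} would let us take $t=\lfloor r^{1/4}\rfloor$ and $m=C\log^2r$ in Lemma~\ref{known}(iii), which is impossible. The vertices of this path and of $B$ show that $A\cap B(x_0,3R)$ contains a vertex within $O(1)$ of every depth between $s_1$ and $2R$.

By Lemma~\ref{known}(iii), for any fixed $m$, each of these vertices is within bounded distance of a vertex $y$ with $u(y)>m$. If $m$ is a large enough constant, Lemma~\ref{known}(ii) implies that $u>0$ throughout $y+\{0,\dots,q-1\}^d$. It follows that $u_+>0$ at every vertex of $B(x_0,R)$ with $s\geq s_1$. By \eqref{envelope}, $Lu_+-\Delta U$ is non-negative on the support of $f$, and at least $1$ where $s_1\leq s\leq-1$. Now \eqref{mass} with $v=u_+$ gives $|s_1|\leq C$.
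\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flat}]
We may assume $|y|>|x|$, so that $|x|=r+O(\log r)$. Take $\nu=x/|x|$ and $p=0$. Both vertices lie in $B(x_0,2R)$, so $s(x)\leq C$ and $s(y)\geq-C$ by Proposition~\ref{window}. Since $|y|-|x|=s(x)-s(y)+O(1)$, the result follows.
\end{proof}

\section{Mean polarization}

To bound $\sigma$ we need cancellation in \eqref{sigma}. It comes from the next result, which says that solutions of $Lv=1$ with the same non-resonant Hessian have nearly the same mean polarization. Let $\kappa:=(d+2)^2+1$.

\begin{prop}\label{mean}
Fix a periodic rotor system. Let $S\geq1$ and $N>0$, and let $H$ be a symmetric matrix of trace $1$ such that
\begin{equation}\label{nonres}
\dist(qHm,\Z^d)\geq N^\kappa/S\qquad\text{for all $m\in\Z^d$ with }0<|m|\leq N^\kappa.
\end{equation}
For $j=1,2$, suppose that $v_j:\Z^d\to\Z$ satisfies $Lv_j=1$ and $|v_j/2d-Q_j|\leq C_1S$ at the vertices of $B(x_j,10S)$, where $Q_j$ is a quadratic polynomial with Hessian $H$. Then
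\[
\big|\varphi_S*P^{v_1}(x_1)-\varphi_S*P^{v_2}(x_2)\big|\leq C/N,
\]
where $C$ may depend on $C_1$.
\end{prop}

We will use the following quantitative form of the div-curl lemma.

\begin{lemma}\label{divcurl}
Let $S$ be large, and let $\|\cdot\|$ denote the root mean square over $B(0,5S)$. Suppose that $\dv V=0$ on this ball, and that $\psi$ is a translate of a lattice function. Define
\[
I(t,t'):=\int\varphi_S(y)\,V(y+t)\cdot\nabla\psi(y+t')\,dy.
\]
\begin{ilist}
\item $|I(0,0)|\leq C\,\|V\|\,\|\psi\|/S$.
\item If $|t|,|t'|\leq T$ and $1\leq T\leq S$, then
\[
|I(t,t')-I(0,0)|\leq C\,\|V\|\,\|\nabla\psi\|\,T/S.
\]
\end{ilist}
\end{lemma}

\begin{proof}
We have $I(0,0)=-\int\psi\dv(\varphi_SV)$. Since $\dv V=0$,
\[
|\dv(\varphi_SV)(y)|\leq CS^{-d-1}\sum_{i,\pm}|V_i(y\pm\tfrac12e_i)|.
\]
Now (i) follows from the Cauchy--Schwarz inequality, and it uses $\psi$ only on $B(0,S+1)$.

For (ii), write $I(t,t')=\int\varphi_S(y-t)V(y)\cdot\nabla\psi(y+t'-t)\,dy$. Replacing $\varphi_S(y-t)$ with $\varphi_S(y)$ causes an error of the permitted size. Then apply (i) to $\psi(\cdot+t'-t)-\psi$; the proof of (i) is valid for any function. The root mean square of this difference over $B(0,S+1)$ is at most $CT\|\nabla\psi\|$, as one sees by summing along lattice paths.
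\end{proof}

\begin{proof}[Proof of Proposition~\ref{mean}]
Polarizations are bounded, so we may assume that $N$ is large. Then \eqref{nonres} forces $S\geq N^\kappa/C$. Put
\[
\ell:=S/N^2,\qquad T:=S/N^{2d+4}.
\]

We first check that
\[
\Xi:=\{Hz+k:\ z\in q\Z^d,\ |z|\leq T,\ k\in\Z^d\}
\]
meets every ball of radius $1/N$. Suppose that it misses one. Take a probability density on $\R^d/\Z^d$ supported in that ball, with Lipschitz constant at most $CN^{d+1}$. Its Fej\'er mean of order $\lceil N^{d+2}\rceil$ is uniformly within $\frac12$ of it. This trigonometric polynomial has constant term $1$, and $O(N^{d(d+2)})$ other coefficients, each of modulus at most $1$. Its average over the points $Hz$ with $z\in q\Z^d\cap[0,T/\sqrt d]^d$ is at most $\frac12$. So for some $m$ with $0<|m|\leq CN^{d+2}$, the average of $\exp(2\pi i\,z\cdot Hm)$ has modulus at least $N^{-d(d+2)}/C$. Summing the geometric series gives
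\[
\dist(qHm,\Z^d)\leq CN^{d(d+2)}/T=CN^{\kappa-1}/S,
\]
contrary to \eqref{nonres}.

After translating $v_2$ by an element of $q\Z^d$ we have $|x_1-x_2|\leq C$. Both sets of hypotheses then hold on $B(x_1,9S)$, and we may evaluate both convolutions at $x_1$, at a cost of $O(1/S)$. Regard $Q_j$ as a lattice function, and let
\[
w_j:=v_j/2d-Q_j,\qquad F_j:=J^{v_j}-\nabla Q_j=\nabla w_j-P^{v_j}.
\]
On $B(x_1,8S)$ we have $\dv F_j=0$, that is, $\Delta w_j=\dv P^{v_j}$. Multiply this by $w_j$ times the square of a cutoff function, and sum by parts (Caccioppoli's inequality). Since $|w_j|\leq C_1S$, we find that $\nabla w_j$ and $F_j$ have root mean square $O(1)$ over $B(x_1,5S)$. Hence they have root mean square $O(N^d)$ over $B(y,5\ell)$, for each $y\in B(x_1,S)$.

Fix such a $y$. Let $w:=w_1-w_2$ and $F:=F_1-F_2$, and put
\[
X:=\varphi_\ell*F,\qquad Y:=\varphi_\ell*\nabla w,
\qquad\text{so that}\quad Y-X=\varphi_\ell*(P^{v_1}-P^{v_2}).
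\]
The vector $DQ_2-DQ_1$ is constant. We can therefore choose $Hz+k\in\Xi$ such that
\[
\xi:=DQ_2-DQ_1+Hz+k
\]
is within $1/N$ of $\frac12(X+Y)(y)$. In particular $|\xi|\leq CN^d$. Lemma~\ref{compare}(i), applied to $v_1$ and $x\mapsto v_2(x+z)+2d\,k\cdot x$, states that
\[
\big(F_1-F_2(\cdot+z)-\xi\big)\cdot\big(\nabla w_1-\nabla w_2(\cdot+z)-\xi+\nabla b\big)\geq0,
\]
where the lattice function $b$ comes from rounding, and $|b|\leq1$.

Integrate this against $\varphi_\ell(\cdot-y)$, and use Lemma~\ref{divcurl} at scale $\ell$. By part (i), the term involving $\nabla b$ is $O(N^d/\ell)$. By part (ii), replacing the shift $z$ with $0$ while keeping $\xi$ fixed changes the remaining terms by $O(N^{2d}T/\ell)$. Both errors are $O(N^{-2})$, so at $y$ we have
\[
\varphi_\ell*(F\cdot\nabla w)-\xi\cdot(X+Y)+|\xi|^2\geq-CN^{-2}.
\]
Completing the square and using the choice of $\xi$, we obtain
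\begin{equation}\label{minty}
\tfrac14|Y-X|^2\leq\varphi_\ell*(F\cdot\nabla w)-X\cdot Y+CN^{-2}
\qquad\text{on }B(x_1,S).
\end{equation}

Now integrate \eqref{minty} against $\varphi_S(\cdot-x_1)$. Each of $\varphi_\ell*(F\cdot\nabla w)$ and $X\cdot Y$ yields an average of the quantities
\[
\int\varphi_S(y-x_1)\,F(y+t)\cdot\nabla w(y+t')\,dy,\qquad |t|,|t'|\leq\ell.
\]
By Lemma~\ref{divcurl}(ii) at scale $S$, these all agree to within $O(\ell/S)=O(N^{-2})$. Thus $|\varphi_S*(Y-X)(x_1)|\leq C/N$, by Jensen's inequality. Removing the convolution with $\varphi_\ell$ costs a further $O(\ell/S)$.
\end{proof}

\section{Roundness}

For Theorems~\ref{T:round} and \ref{T:ae} it remains to bound $\sigma$, for a suitable $p$. Use a smooth dyadic partition of unity around $x_0$ in \eqref{sigma}. By \eqref{kernel},
\[
\sigma=O(1)+\sum_\rho\rho^{-d}\int_B(P-p)\cdot f_\rho,
\]
where $\rho$ runs over the powers of $2$ in $[R,r/4]$, and $f_\rho$ is supported in $B(x_0,\rho)$, with $|f_\rho|\leq C$ and $|Df_\rho|\leq C/\rho$ on $B$. Let
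\[
\Omega_\rho:=B(x_0,\rho)\cap B(0,\varrho-20R).
\]
Restricting the integral to $\Omega_\rho$, and then replacing $P$ with $\varphi_S*P$ for some $S\leq R$, changes the corresponding term by $O(R/\rho)$. These errors have bounded sum. So for any choice of scales $S(\rho)\in[1,R]$,
\begin{equation}\label{dyadic}
|\sigma|\leq C+C\sum_\rho\rho^{-d}\int_{\Omega_\rho}\big|\varphi_{S(\rho)}*P-p\big|.
\end{equation}
Let $\alpha:=1/(\kappa(2d+2))$.

\begin{lemma}\label{offset}
Fix $\delta>0$ and a symmetric rotor system with offset $c$. For $N\geq1$ we have $|\varphi_R*P(x)-c|\leq C_\delta/N$ whenever $\delta r\leq|x|\leq\varrho-20R$, except on a set that meets each ray from the origin in length at most $C_\delta N^{\kappa(d+1)}R$.
\end{lemma}

\begin{proof}
Symmetry means that $L\theta=0$ and
\[
M_{-e}(a-x,k)=M_e(x,k+\theta(x))-M_e(x,\theta(x)).
\]
Hence the mirror image $u^*(y):=u(a-y)+\theta(y)$ satisfies
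\[
Lu^*(y)=(Lu)(a-y),\qquad P^{u^*}(y)=P^\theta(y)-P(a-y).
\]
The function $P^\theta$ is periodic with mean $2c$, so
\[
\varphi_R*P^{u^*}(a-x)=2c-\varphi_R*P(x)+O(1/R).
\]
A point reflection preserves Hessians. By Lemma~\ref{coarse}(i), we may thus apply Proposition~\ref{mean} to $u$ at $x$ and $u^*$ at $a-x$, with $S=R$, provided that $H(x)$ satisfies \eqref{nonres}. In that case $N\leq CR$, and the required bound follows.

To estimate the exceptional set, fix $m\neq0$ and a ray. By \eqref{hessian}, along the ray $qH(x)m$ is an affine function of $t=(r/|x|)^d\in[1,\delta^{-d}]$. The eigenvalues of $\hat x\hat x^\top-I/d$ have modulus at least $1/d$, so some coordinate of this function has slope at least $1/C$ in modulus. That coordinate is within $N^\kappa/R$ of an integer on a set of $t$ of measure at most $C_\delta N^\kappa/R$. This corresponds to length at most $C_\delta N^\kappa r/R=C_\delta N^\kappa R$ on the ray. Now sum over the $O(N^{\kappa d})$ choices of $m$.
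\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:round}]
Take $p=c$ and $S(\rho)=R$ in \eqref{dyadic}. For each $\rho$, use Lemma~\ref{offset} with $\delta=\frac12$ and $N=(\rho/R)^\alpha$. The exceptional part of $\Omega_\rho$ has volume at most
\[
CN^{\kappa(d+1)}R\rho^{d-1}=C(R/\rho)^{1/2}\rho^d.
\]
So the term indexed by $\rho$ is at most $C(R/\rho)^\alpha$, and $|\sigma|\leq C$ uniformly in $\nu$. By Lemma~\ref{known}(i) we need only consider vertices $x$ with $|x|=r+O(\log r)$. For these, apply Proposition~\ref{window} with $\nu=x/|x|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ae}]
Let $\eta=\eta(\nu)$ be the largest number in $[0,1]$ such that
\[
\dist\big(q(\nu\cdot m)\nu,\Z^d\big)\geq\eta\,|m|^{-2d-1}\qquad\text{for all }m\in\Z^d\setminus\{0\}.
\]
Suppose that $q(\nu\cdot m)\nu$ is within $\epsilon<\frac12$ of $k\in\Z^d$. If $k=0$ then $|\nu\cdot m|\leq\epsilon$. Otherwise $\nu$ is within $C\epsilon$ of $\pm k/|k|$, and there are $O(|m|^d)$ choices of $k$. So for a given $m$, such $\nu$ have measure at most $C\epsilon|m|^d$. Summing over $m$ shows that $\{\eta<\epsilon\}$ has measure at most $C\epsilon$. By Proposition~\ref{window}, it is therefore enough to show that for $\eta>0$ and a suitable $p$,
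\begin{equation}\label{goal}
|\sigma|\leq C+C\log(1/\eta).
\end{equation}

Take $p:=\varphi_R*P(x_0-30R\nu)$ and $S=S(\rho):=\min(r/\rho,r^{1/4})$ in \eqref{dyadic}. On the set $\Omega_{r/S}$, which contains $\Omega_\rho$, we have $|H(x)-\nu\nu^\top|\leq C/S$. So at these points Lemma~\ref{coarse}(i) remains true with Hessian $\nu\nu^\top$ in place of $H(x)$. This matrix satisfies \eqref{nonres} with $N=(\eta S)^\alpha$. By Proposition~\ref{mean} with $v_1=v_2=u$, the oscillation of $\varphi_S*P$ over $\Omega_{r/S}$ is at most $C(\eta S)^{-\alpha}$.

Up to an error $O(S/R)=O(1/S)$, the vector $p$ is an average of $\varphi_S*P$ over a ball contained in $\Omega_{r/S}$. Hence the term of \eqref{dyadic} indexed by $\rho$ is at most $C\min(1,(\eta S)^{-\alpha})$. The terms with $\rho\geq r^{3/4}$ sum to at most $C+C\log(1/\eta)$. There are $O(\log r)$ others, all with $S=r^{1/4}$. They sum to $O(1)$ if $\eta\geq r^{-1/8}$, and to $O(\log r)=O(\log(1/\eta))$ otherwise. This proves \eqref{goal}.
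\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:centre}]
For any lattice function $h$, \eqref{basic} gives
\begin{equation}\label{moment}
\sum_{x\in A}h(x)-nh(0)=\sum\frac{u}{2d}\,\Delta h+\int\nabla h\cdot P,
\end{equation}
and $P$ vanishes on edges that do not meet $A$. The choice $h(x)=|x|^2$ shows that $\sum u=O(r^{d+2})$.

Let $f$ be a harmonic polynomial, and take $h(x)=f(x/r)$. Then $\Delta h=O(r^{-4})$ on $A$, so the right side of \eqref{moment} is $\int_BDh\cdot(\varphi_R*P)+o(r^{d-1})$. By Lemma~\ref{offset}, for fixed $\delta$ and $N$, replacing $\varphi_R*P$ with $c$ changes the integral by at most $(C\delta^d+C_\delta/N+o(1))r^{d-1}$, where constants may now depend on $f$. Let $n\to\infty$, then $N\to\infty$, then $\delta\to0$. Using the mean value property twice, we get
\[
\sum_{x\in A}h(x)=nh(0)+n\,c\cdot Dh(0)+o(r^{d-1})=\int_{B(c,r)}f(x/r)\,dx+o(r^{d-1}).
\]
The left side differs from $\int_{A_n^\square}f(x/r)\,dx$ by $O(r^{d-2})$. This proves the formula for harmonic polynomials, and the linear ones give the centre of mass.

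By Theorem~\ref{T:round}, the symmetric difference of $A_n^\square$ and $B(c,r)$ lies within bounded distance of the sphere of radius $r$, and so has volume $O(r^{d-1})$. The general case follows, since harmonic polynomials are uniformly dense in the continuous functions on the unit sphere.
\end{proof}

\section*{Open Questions}

\begin{ilist}
\item For $d\geq3$, does Theorem~\ref{T:round} hold for every periodic rotor system? A test case is that of aligned rotors on $\Z^3$ with the order $e_1,-e_1,e_2,-e_2,e_3,-e_3$. By \eqref{goal}, the error can be unbounded in a fixed direction $\nu$ only if $\eta(\nu)=0$, as happens along the axes.
\item Does $A_n$ ever have holes, for the standard system on $\Z^d$? By Theorem~\ref{T:round}, any hole lies within bounded distance of the sphere of radius $r$.
\end{ilist}

\end{document}
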